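\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\lap}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Asymptotic stability of Choquard groundstates]{Groundstates of nonlinear Choquard equations: asymptotic stability without spectral assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large time behaviour of the Choquard equation
\[
 i\partial_t\psi+\Delta\psi+(I_2\ast|\psi|^p)|\psi|^{p-2}\psi=0\quad\text{in }\R\times\R^3,
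\]
where $I_2$ is the Newtonian potential. For all but countably many $p\in(2,\frac73)$, we prove that every radial solution starting near the groundstate in $H^1$ splits into a solitary wave, a free wave and a remainder whose gradient tends to $0$ in $L^2$. Nothing is assumed about internal modes, threshold resonances or the Fermi golden rule. The damping comes from the zeros that a perturbation creates in the exponential tail of the groundstate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\in(2,\frac73)$ and $I_2(x)=1/(4\pi|x|)$. This paper is concerned with the problem
\begin{equation}\label{eqTime}
 i\partial_t\psi+\Delta\psi+(I_2\ast|\psi|^p)|\psi|^{p-2}\psi=0\quad\text{in }\R\times\R^3,
\end{equation}
known as the time-dependent Choquard or generalized Hartree equation. If $u$ solves
\begin{equation}\label{eqStat}
 -\Delta u+u=(I_2\ast|u|^p)|u|^{p-2}u\quad\text{in }\R^3
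\end{equation}
and $u_\kappa(x)=\kappa^{2/(p-1)}u(\kappa x)$, then $e^{i\kappa^2t}u_\kappa$ is a solitary wave of \eqref{eqTime}. The exponent $\frac73$ is mass critical, and $p=2$ gives the Schr\"odinger--Newton equation.

V.~Moroz and J.~Van Schaftingen \cite{MVS} have constructed a groundstate $u$ of \eqref{eqStat}, shown that it is positive and radial, and determined its decay. Its uniqueness and nondegeneracy are due for $p=2$ to E.~H.~Lieb \cite{Lieb}, E.~Lenzmann \cite{Lenzmann} and J.~Wei and M.~Winter \cite{WW}, for $p$ near $2$ to C.-L.~Xiang \cite{Xiang}, and for all subcritical $p\ge2$ to S.~Fan, G.-D.~Li and J.~Zhang \cite{FLZ}. In our range the solitary wave is spectrally stable \cite{GS}, and orbitally stable by the arguments of \cite{CL,Weinstein}. These facts do not say whether a perturbed groundstate settles down or keeps oscillating. We prove that it settles down.

\begin{theorem}\label{thmMain}
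There is a countable set $\mathcal E$ such that for every $p\in(2,\frac73)\setminus\mathcal E$ there exists $\varepsilon_0>0$ with the following property. If $\psi$ is a radial solution of \eqref{eqTime} and $\|\psi(0)-u\|_{H^1}\le\varepsilon_0$, then there exist $\kappa_+>0$, $\psi_+\in H^1(\R^3)$ and $\vartheta\in C^1(\R;\R)$ such that
\[
 \lim_{t\to\infty}\bigl\|\nabla\bigl(\psi(t)-e^{i\vartheta(t)}u_{\kappa_+}-e^{it\Delta}\psi_+\bigr)\bigr\|_{L^2(\R^3)}=0 .
\]
In particular $e^{-i\vartheta(t)}\psi(t)\to u_{\kappa_+}$ in $L^s(\R^3)$ for every $s\in(2,6]$.
\end{theorem}

This rules out radial breathers and quasiperiodic solutions near the groundstate.

\begin{corollary}\label{corCompact}
Under the assumptions of theorem~\ref{thmMain}, if $\{\psi(t):t\ge0\}$ is relatively compact in $L^2(\R^3)$, then $\psi$ is a solitary wave.
\end{corollary}

The obstacle to asymptotic stability is that the linearized equation can have localized periodic solutions, the \emph{internal modes}. Since the works of I.~M.~Sigal \cite{Sigal}, V.~S.~Buslaev and G.~S.~Perelman \cite{BP} and A.~Soffer and M.~I.~Weinstein \cite{SW}, their damping is deduced from the nonvanishing of certain coupling integrals, the \emph{Fermi golden rule}. The general three-dimensional theorems of S.~Cuccagna \cite{Cuccagna}, D.~Bambusi \cite{Bambusi} and S.~Cuccagna and M.~Maeda \cite{CM1} concern smooth local nonlinearities, and assume this rule together with spectral and nonresonance conditions. On the line, such conditions have been verified near the integrable cubic equation by Y.~Martel \cite{Martel}, G.~Rialland \cite{Rialland} and S.~Cuccagna and M.~Maeda \cite{CM2}; see also \cite{CM3}, where analyticity in the exponent is used.

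We know of no earlier asymptotic stability theorem for a groundstate of \eqref{eqTime}, even a conditional one. The nonlinearity is not twice differentiable, it becomes long range as $p\to2$, and there are solitary waves of arbitrarily small $H^1$ norm. Theorem~\ref{thmMain} allows any number of internal modes, any resonances among them, and a resonance at the threshold.

Our proof starts from the \emph{decay asymptotics} $u(x)\sim c_*e^{-|x|}/|x|$ of \cite{MVS}. For all but countably many $p$, every internal mode decays more slowly than $u$. A persistent oscillation therefore overtakes the groundstate at some large radius $R$. The phase of $\psi$ rotates at different speeds on the two sides of this radius, so $\psi$ has zeros. At a zero the function $|\psi|^{p-2}\psi$ is singular, and it emits high frequency waves of amplitude at least $R^{-C}e^{-(p-1)R}$. We show that neither the core nor the far field can cancel this emission, whose total amount is limited by the energy.

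The set $\mathcal E$ contains the rational numbers, and we do not know whether any exponent really has to be excluded. The method does not cover $p=2$, where the nonlinearity is smooth, or nonradial perturbations. We do not claim that the remainder tends to $0$ in $L^2$. The topology of theorem~\ref{thmMain} is that of T.~Tao's decomposition of radial solutions of the cubic Schr\"odinger equation \cite{Tao} (see also \cite{LS}), and we define $\psi_+$ as he does. We also use the incoming and outgoing waves of V.~Enss \cite{Enss}, and a localized virial inequality in the spirit of \cite{KMM}.

Section~\ref{secPrelim} fixes the notation and section~\ref{secLinear} treats the linearized equation. We estimate the core in section~\ref{secCore} and the far field in section~\ref{secFar}. The emission by zeros is computed in section~\ref{secZeros} and transferred to solutions in section~\ref{secLower}. Theorem~\ref{thmMain} and its corollary are proved in section~\ref{secEnd}.

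\section{Preliminaries}\label{secPrelim}

\subsection{Radial solutions}
We write $q=p-1$, $\nu=p-2\in(0,\frac13)$, $f(z)=|z|^\nu z$ and $\jp t=1+|t|$. We fix a smooth even function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$, and set $\chi_L(r)=\chi(r/L)$, $P_{\le\xi}=\chi(i\partial_r/\xi)$ and $P_{>\xi}=1-P_{\le\xi}$. The notation $O(\rho^{-\infty})$ means $O(\rho^{-N})$ for every $N$.

A radial function $\psi$ is identified with the odd function $w(r)=r\psi(r)$. Then $\|\nabla\psi\|_{L^2}^2=4\pi\int_0^\infty|w'|^2$, and by Newton's theorem \eqref{eqTime} becomes
\begin{gather*}
 i\partial_tw+w''+F(w)=0,\qquad F(w)=V[w]\,|r|^{-\nu}f(w),\\
 V[w](r)=\int_0^\infty\frac{|w(s)|^ps^{-\nu}}{\max(|r|,s)}\,ds .
\end{gather*}
On bounded sets of $H^1$ one has $|w|\lesssim\min(1,r^{1/2})$, $0\le-rV'\le V\lesssim\jp r^{-1}$, $\|F\|_{L^2}\lesssim1$ and
\begin{equation}\label{eqShort}
 |F|\lesssim r^{-q}|w|,\qquad|\partial_rF|\lesssim r^{-q}\bigl(|w'|+|w|/r\bigr)\qquad\text{for }r\ge1 .
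\end{equation}
The Cauchy problem is globally well posed in $H^1$, and mass and energy are conserved \cite{GV,AR}. We shall use the smoothing estimates of C.~Kenig, G.~Ponce and L.~Vega \cite{KPV}:
\begin{equation}\label{eqKato}
\begin{split}
 \bigl\||\partial_r|^{1/2}e^{it\partial_r^2}h\bigr\|_{L^\infty_rL^2_t}&\lesssim\|h\|_{L^2},\\
 \Bigl\|\partial_r\int_{\pm(t-s)>0}e^{i(t-s)\partial_r^2}h(s)\,ds\Bigr\|_{L^\infty_rL^2_t}&\lesssim\|h\|_{L^1_rL^2_t}.
\end{split}
\end{equation}

\subsection{The groundstate}
Set $Q_\kappa=ru_\kappa$, $Q=Q_1$, $\Lambda Q=\partial_\kappa Q_\kappa|_{\kappa=1}$ and $W=V[Q]u^\nu$. The linearization at $e^{it}Q$, for a perturbation $e^{it}z$, is $\D z=0$, where
\begin{gather*}
 \D z=i\partial_tz-L_-z+\mathcal K\Re z,\qquad L_-=-\partial_r^2+1-W,\qquad L_+=L_--\mathcal K,\\
 \mathcal K\phi=\nu W\phi+p\,u^\nu Q\int_0^\infty\frac{(u^\nu Q\phi)(s)}{\max(r,s)}\,ds .
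\end{gather*}
These operators act on $(0,\infty)$ with a Dirichlet condition. We rely on the following known results.
\begin{itemize}
\item For $2\le p<5$, equation \eqref{eqStat} has exactly one positive radial solution in $H^1$. The operator $L_+$ is invertible and has exactly one negative eigenvalue \cite[theorems 1.2 and 1.3]{FLZ}.
\item For $p>2$, $e^rQ(r)\to c_*\in(0,\infty)$ \cite[theorem 4]{MVS}. By the equation, $Q=c_*e^{-r}+O(e^{-qr})$.
\item As $p\searrow2$, $u$ converges in $H^1$ to the groundstate for $p=2$ \cite[section 2]{Xiang}.
\end{itemize}
One has $L_-Q=0$, $L_+\Lambda Q=-2Q$ and, for $p<\frac73$, $(\Lambda Q,Q)>0$. Hence for some $\tau_0>0$
\begin{equation}\label{eqCoercive}
 (L_\pm\phi,\phi)\ge\tau_0\|\phi\|_{L^2}^2\qquad\text{if }\phi\perp Q,
\end{equation}
which implies orbital stability \cite{Weinstein}.

\subsection{The size of the tail}
In view of orbital stability, $w$ will always denote a solution that stays for all $t\in\R$ within a small $H^1$ distance $\varepsilon$ of $\{e^{i\vartheta}Q:\vartheta\in\R\}$. Constants never depend on $w$.

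Fix a real $\varphi\in C_c^\infty(0,\infty)$ with $(Q,\varphi)\ne0\ne(\Lambda Q,\varphi)$. The conditions
\[
 w=e^{i\vartheta}Q_\kappa+\eta,\qquad(\eta,\varphi)=0
\]
define $C^1$ functions $\vartheta(t)$ and $\kappa(t)$ with $|\kappa-1|+\|\eta\|_{H^1}\lesssim\varepsilon$. With $F_\eta=F(w)-F(e^{i\vartheta}Q_\kappa)$, we have
\begin{gather}
 i\partial_t\eta+\eta''=-F_\eta+e^{i\vartheta}\bigl((\dot\vartheta-\kappa^2)Q_\kappa-i\dot\kappa\,\partial_\kappa Q_\kappa\bigr),\label{eqEta}\\
 |\dot\kappa|+|\dot\vartheta-\kappa^2|\lesssim|(\eta,\varphi'')|+|(F_\eta,\varphi)|.\label{eqMod}
\end{gather}

For $r\ge1$ let $\|h\|_{t,r}$ be the norm of $L^2((t,t+1);H^1(r-1,r))$. The function $w$ is uniformly $C^{1/2}$ in $r$ and $C^{1/4}$ in $t$. Therefore, on the corresponding box,
\begin{equation}\label{eqSup}
 |w|\lesssim\|w\|_{t,r}^{1/4},
\end{equation}
and the same holds for $e^{-it}w-Q$. Fix $C_0$ such that $\|Q_\kappa\|_{H^1(r-1,r)}\le\frac12C_0e^{-\kappa r}$ for $\kappa$ near $1$. Our main quantity is
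\[
 \delta_n=\max_{r\ge1}\ r^{-2}\bigl(\|w\|_{n,r}-C_0e^{-\kappa(n)r}\bigr)_+,\qquad n\in\mathbb Z .
\]
It measures the height at which the solution leaves the tail of the groundstate. Clearly $\delta_n\lesssim\varepsilon$.

\section{The linearized equation}\label{secLinear}

\subsection{Rapidly decaying solutions}
We first show that no linear oscillation decays as fast as the groundstate.

\begin{proposition}\label{propLinear}
There is a countable set $\mathcal E_1$ such that for every $p\in(2,\frac73)\setminus\mathcal E_1$ there exists $\mu_0<1$ with the following property. If $\mu>\mu_0$, if $z$ is a tempered distribution in $t$ with values in $e^{-\mu r}L^2$, and if $\D z=0$, then $z(t)\in\R\,iQ+\R\,\Lambda Q$ for every $t$.
\end{proposition}

The function $ae^{-i\tau t}+\bar be^{i\tau t}$ solves $\D z=0$ when $(a,b)$ lies in the kernel of
\begin{gather*}
 \mathcal L(\tau)=\operatorname{diag}(-\partial_r^2+1-\tau,\,-\partial_r^2+1+\tau)-\mathcal V,\\
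 \mathcal V(a,b)=\bigl(Wa+\tfrac12\mathcal K(a+b),\,Wb+\tfrac12\mathcal K(a+b)\bigr).
\end{gather*}
With $\phi=a+b$ and $\zeta=b-a$, this reads
\begin{equation}\label{eqEigen}
 L_-\zeta=-\tau\phi,\qquad L_-\phi=-\tau\zeta+\mathcal K\phi .
\end{equation}
Suppose that $\tau\in\mathbb C\setminus\{0\}$ and that \eqref{eqEigen} has a nontrivial $L^2$ solution. Then $\phi\perp Q$ and $(L_+\phi,\phi)=\tau^2(L_-^{-1}\phi,\phi)$, so \eqref{eqCoercive} gives
\begin{equation}\label{eqReal}
 \tau\in\R\quad\text{and}\quad|\tau|\ge\tau_0 .
\end{equation}

Let $X_\mu=e^{-\mu r}L^2(0,\infty)^2$. For $0<\mu<1$ we consider $\mathcal L(\tau)$ on $X_\mu$, with domain $e^{-\mu r}(H^2\cap H^1_0)^2$. As $\mathcal V$ is relatively compact, $\mathcal L(\tau)$ is Fredholm when $\mu\ne\Re\sqrt{1\pm\tau}$. Between these values of $\mu$ its index is constant, and hence so is its kernel. We call a pair $(p,\tau)$ with $\tau>0$ \emph{exceptional} if this kernel is nontrivial for $\sqrt{(1-\tau)_+}<\mu<1$.

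\begin{lemma}\label{lemAnalytic}
For $0\le\mu<1$, the bounded operator $\mathcal V$ on $X_\mu$ depends continuously on $p\in[2,\frac73)$ and extends holomorphically near every $p\in(2,\frac73)$.
\end{lemma}

\begin{proof}
Let $p>2$. For complex $p'$ near $p$, look for a solution of \eqref{eqStat} of the form $u(1+h)$, with $h$ radial, continuous and small in $L^\infty$:
\[
 1+h=u^{-1}(1-\Delta)^{-1}\bigl[(I_2\ast(u+uh)^{p'})(u+uh)^{p'-1}\bigr].
\]
The bracket is $O(e^{-(1+\nu/2)|x|})$, so the right-hand side is holomorphic in $(p',h)$ and has a compact derivative in $h$. Since $L_+$ is injective, the implicit function theorem applies. By uniqueness it yields the groundstate for real $p'$. This proves holomorphy.

As $p\searrow2$, elliptic regularity makes the convergence of $u$ uniform. As $W\lesssim1/r$, comparison gives $Q\le C_\mu e^{-\mu r}$ uniformly in $p$, for every $\mu<1$. Continuity at $2$ follows.
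\end{proof}

The next proof uses Newton's theorem as in \cite{Lieb,Lenzmann}, but integrates from infinity, as D.~Li and K.~Yang \cite{LY} do for the cubic Schr\"odinger equation.

\begin{lemma}\label{lemTwo}
No pair $(2,\tau)$ is exceptional.
\end{lemma}

\begin{proof}
Let $(a,b)$ be a real nontrivial element of the kernel. Since $\phi\perp Q$,
\begin{equation}\label{eqNewton}
 \mathcal K\phi(r)=-2Q(r)\int_r^\infty\Bigl(\frac1r-\frac1s\Bigr)Q\phi\,ds .
\end{equation}
Put $a^*(r)=\sup_{s\ge r}e^{\mu(s-r)}|a(s)|$, and likewise $b^*$. Then $|\mathcal V(a,b)|=o(a^*+b^*)$ as $r\to\infty$.

Because $\mu>\Re\sqrt{1-\tau}$, the function $a$ is obtained by integrating its equation from infinity, whence $a^*=o(b^*)$. Thus $b''-(1+\tau)b=o(b^*)$, and comparison with $e^{-\mu s}$ on $[r,\infty)$ gives $b^*(r)\le2|b(r)|$ for large $r$. If $b$ vanished at such a point, $(a,b)$ would vanish near infinity, and then everywhere by uniqueness for Volterra equations. So we may assume that $\phi$ and $\zeta$ are positive near infinity.

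On any interval $(r_0,\infty)$ where they are positive, \eqref{eqEigen} and \eqref{eqNewton} give $(Q^2(\phi/Q)')'>0$ and $(Q^2(\zeta/Q)')'>0$. The Wronskians vanish at infinity, so $\phi/Q$ and $\zeta/Q$ decrease on that interval. Hence $\phi>0$ on $(0,\infty)$, which contradicts $\phi\perp Q$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{propLinear}]
Let $p$ range over a compact subset of $[2,\frac73)$. By lemma~\ref{lemAnalytic} and \eqref{eqReal}, the exceptional values of $\tau$ stay away from $0$. They are also bounded. Indeed for large $\tau$, integrating the equation of $a$ from infinity and using the decaying Green function for $b$, we get $\|(a,b)\|_{X_{1/2}}\lesssim\tau^{-1/2}\|\mathcal V(a,b)\|_{X_{1/2}}$. Moreover limits of exceptional pairs are exceptional, since injective Fredholm operators form an open set.

Let $\mathcal Z$ be the set of accumulation points of exceptional pairs, and let $(p,\tau)\in\mathcal Z$. By lemma~\ref{lemTwo}, $p>2$. Near $(p,\tau)$, the complex pairs for which $\mathcal L$ is not injective on $X_\mu$ form an analytic subset of $\mathbb C^2$. This subset contains a complex curve through $(p,\tau)$, and by \eqref{eqReal} the first coordinate is not constant on it. By Puiseux's theorem the curve contains points $(p',\tau')$ depending continuously on the real number $p'\le p$. By \eqref{eqReal} again, $\tau'$ is real, so these points lie in $\mathcal Z$. The first coordinate thus has no minimum on $\mathcal Z$, and the first paragraph forces $\mathcal Z=\emptyset$. The exceptional pairs are therefore countable. Let $\mathcal E_1$ be the set of their first coordinates.

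Let $p\notin\mathcal E_1$ and $\mu_0=\sqrt{(1-\tau_0)_+}$. We may assume $\mu<1$. Near each real $\tau\ne0$, $\mathcal L(\tau)$ has a smooth left inverse on $X_\mu$. The Fourier transform of $z$ in $t$ is thus supported at $0$, and $z$ is a polynomial in $t$. After subtracting a multiple of the solution $\Lambda Q+2itQ$, we have $\Re z\perp Q$. The quantity $(L_+\Re z,\Re z)+(L_-\Im z,\Im z)$ is conserved, so by \eqref{eqCoercive} $z$ is bounded, hence constant, modulo $\R\,iQ$. Then $L_-\Im z=0$ and $L_+\Re z\in\R Q$, which gives $z\in\R\,iQ$.
\end{proof}

\subsection{The resolvent}

\begin{lemma}\label{lemResolvent}
Let $p\in(2,\frac73)$.

\textup{(i)} There are a finite symmetric set $\Sigma\supset\{0,\pm1\}$ and, for $\tau\in\R\setminus\Sigma$, a left inverse $\mathcal R(\tau)$ of $\mathcal L(\tau)$ on functions of bounded support, with the following property. If $\operatorname{dist}(\tau,\Sigma)\ge\sigma$ and $M\ge1/\sigma\ge10/\nu$, then
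\[
 \|\partial_\tau^j\mathcal R(\tau)h\|_{H^1(0,M)}\le C_jM^{C+3j/2}\|e^{r/M}h\|_{L^2}.
\]

\textup{(ii)} For large real $k$, the equation $\mathcal L(1+k^2)(a,b)=0$ has a solution
\[
 a=e^{ikr}-S(k)e^{-ikr}+O(e^{-\nu r/4}),\qquad b=O(e^{-\nu r/4}).
\]
All the $k$--derivatives of the remainders obey the same bound, and $S$ is bounded with all its derivatives.
\end{lemma}

\begin{proof}
Let $\mathcal R_0$ be the diagonal operator with kernels $(e^{-\kappa_\pm|r-s|}-e^{-\kappa_\pm(r+s)})/(2\kappa_\pm)$, where $\kappa_\pm=\sqrt{1\pm\tau}\in[0,\infty)\cup i[0,\infty)$. The operator $\mathcal V$ maps $X_{-\nu/2}$ into $X_{\nu/2}$. So for $\Re\kappa_\pm\ge-\nu/4$, $\mathcal R_0\mathcal V$ is a holomorphic family of compact operators on $X_{-\nu/2}$, with norm $O(|\tau|^{-1/2})$ at infinity.

By the analytic Fredholm theorem on the curve $\kappa_+^2+\kappa_-^2=2$, the inverse $(1-\mathcal R_0\mathcal V)^{-1}$ has finitely many poles over the real $\tau$ axis, each of finite order. Put them in $\Sigma$ and set $\mathcal R=\mathcal R_0+\mathcal R_0\mathcal V(1-\mathcal R_0\mathcal V)^{-1}\mathcal R_0$. Each derivative in $\tau$ costs at most a factor $M\sigma^{-1/2}+\sigma^{-1}$, which gives (i). For (ii), take $(a,b)=(1-\mathcal R_0\mathcal V)^{-1}(2i\sin kr,0)$ and use Cauchy's estimates in the strip $|\Im k|\le\nu/4$.
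\end{proof}

\section{Decay in the core}\label{secCore}

In this section we show that a small tail forces the whole perturbation to be small.

\begin{proposition}\label{propCore}
Let $p\notin\mathcal E_1$ and $\beta=\min(\frac1{20},\frac{1-\mu_0}2)$, and let $0<\theta<\min(\beta,\frac\nu5)$. If $\varepsilon$ and $\delta=e^{-R}$ are small enough and
\begin{equation}\label{eqEnvelope}
 \delta_n\le4\delta\jp n^{1/2}\qquad\text{for every }n\in\mathbb Z,
\end{equation}
then for every $t\in\R$ and $r\in[1,R]$,
\[
 \|\eta\|_{t,r}\le\delta^\beta\jp te^{-(1-\beta-\theta)r},\qquad
 \int_t^{t+1}|\dot\kappa|+|\dot\vartheta-\kappa^2|\lesssim\delta^\beta\jp t .
\]
\end{proposition}

\begin{lemma}\label{lemSideways}
Let $0<\mu<\mu'$ and $N\in\mathbb N$. If $z\in L^\infty(\R;H^1(\R))$ has bounded support in $r$ and $i\partial_tz+z''=h$, then
\[
 \sup_{r\ge1}e^{\mu r}\|z\|_{0,r}\lesssim\int_\R e^{\mu'|r|}\,\|\jp t^{-N}h(t,r)\|_{L^2_t}\,dr .
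\]
\end{lemma}

\begin{proof}
After a Fourier transform in $t$, the equation is $\hat z''-\lambda\hat z=\hat h$. As the support is bounded, $\hat z=E\ast\hat h$ for any fundamental solution $E$. Glue $-e^{-\sqrt\lambda|x|}/(2\sqrt\lambda)$, for $\lambda>\mu^2$, and $-1_{x<0}\sinh(\sqrt\lambda x)/\sqrt\lambda$, for $\lambda<\mu'^2$, by a partition of unity in $\lambda$. All the $\lambda$--derivatives of $E$ and $\partial_xE$ are then $O(e^{-\mu x})$ for $x>0$ and $O(e^{\mu'|x|})$ for $x<0$. It remains to recall that a multiplier with $N$ bounded derivatives is bounded on $\jp t^NL^2$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{propCore}]
Let $\mu=1-\beta-\theta>\mu_0$ and $\mu'=\mu+\theta/2$. For small $\varepsilon$, \eqref{eqEnvelope} gives
\begin{equation}\label{eqRough}
 \|w\|_{t,r}\lesssim e^{-(1-\theta/4)r}+\delta\jp t^{1/2}r^2 .
\end{equation}
By \eqref{eqSup}, $|w|\lesssim r^{1/2}e^{-r/5}$ for $r\le R+1$ and $|t|\le\delta^{-3\beta}$. In this region
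\begin{equation}\label{eqFeta}
 |F_\eta|\lesssim r^{-\frac\nu2}e^{-\frac{\nu r}5}|\eta|+e^{-r}\Bigl(\int_0^Rs^{-\frac q2}e^{-\frac s5}|\eta|\,ds+\int_R^\infty\frac{|w|^2}s\,ds+\delta\Bigr).
\end{equation}
The last integral is bounded. Splitting it at $s=\delta^{-2/5}$, we see that its norm in $L^1(t,t+1)$ is $O(\delta^{2/5}\jp t)$, so that its norm in $L^2(t,t+1)$ is $O(\delta^{1/5}\jp t)$. By \eqref{eqMod}, the second assertion thus follows from the first; it is trivial for $\jp t\ge\delta^{-\beta}$.

Let $E(t)=\sup_{1\le r\le R}e^{\mu r}\|\eta\|_{t,r}$. By \eqref{eqRough}, $E(t)\lesssim\jp t^{1/2}$, so $E(t)/\jp t$ attains its maximum at some $t_1$. Assume that $E_1=E(t_1)>\delta^\beta\jp{t_1}$ along a sequence of solutions with $\varepsilon,\delta\to0$. Then $\jp{t_1}\lesssim\delta^{-2\beta}$ and $E(t)\le E_1\jp{t-t_1}$.

We claim that $\eta(t_1+\cdot)/E_1\to0$ in $L^2_{\mathrm{loc}}(\R^2)$. This is clear if $E_1$ stays away from $0$, so let $E_1\to0$. By \eqref{eqEta}, \eqref{eqMod} and \eqref{eqFeta}, the functions $(e^{-i\vartheta}\eta)(t_1+\cdot)/E_1$ are locally bounded in $L^2_tH^1_r\cap H^1_tH^{-1}_r$. A subsequence therefore converges in $L^2_{\mathrm{loc}}$. Its limit $z$ satisfies $\|z\|_{t,r}\le\jp te^{-\mu r}$, $(z,\varphi)=0$ and
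\[
 \D z=\alpha_1(t)Q+i\alpha_2(t)\Lambda Q,
\]
with $\alpha_1,\alpha_2$ real and tempered. Since $\D(A_1iQ+A_2\Lambda Q)=(2A_2-\dot A_1)Q+i\dot A_2\Lambda Q$, proposition~\ref{propLinear} gives $z(t)\in\R\,iQ+\R\,\Lambda Q$. The condition $(z,\varphi)=0$ yields $z=0$, as claimed.

Apply lemma~\ref{lemSideways}, centred at $t_1$, to $\eta$ cut off between $|r|=R$ and $|r|=R+1$. Times $|t|\ge\delta^{-3\beta}$ contribute $O(\delta)$ if $N$ is large. By \eqref{eqRough}, the layer $R\le|r|\le R+1$ contributes $O(\delta^{\beta+\theta/4}\jp{t_1})$. The rest is $o(E_1)$ by \eqref{eqMod}, \eqref{eqFeta}, the claim and dominated convergence, because $\mu'-\mu<\nu/5$. Hence $E_1=o(E_1)$, a contradiction.
\end{proof}

\section{The far field}\label{secFar}

Slow waves may stay forever at large distances. We show that they produce very little at high frequencies. Define
\[
 Y_{\rho,\xi}(t)=\rho^{-1/2}\|P_{>\xi}w(t)\|_{H^1(\rho,2\rho)},\qquad V_\rho(t)=\int_0^\infty(1-\chi_\rho)|w|^pr^{-q}\,dr .
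\]
Assume that the $\delta_n$ are not all zero. Fix $K\ge2$, $\gamma>0$ and a bounded interval $I$ with $|I|\ge1$. Set $\bar q=q+2\gamma$ and
\begin{gather}
 \NN^2=1+\sup_{|J|=|I|}\ \sum_{n\in J}\delta_n^{2q+3\gamma},\label{eqN}\\
 \|h\|_{(\rho)}=\inf\Bigl\{\NN^{-1}\|h_1\|_{L^2(\R)}+\rho^K\sup_{|J|=\rho^2}\|h_2\|_{L^2(J)}\ :\ 1_Ih=h_1+h_2\Bigr\},\notag
\end{gather}
where $J$ runs over intervals. This norm increases with $\rho$, is comparable for comparable values of $\rho$, and is at most $\rho^{K+1}\sup|h|$. Moreover,
\begin{equation}\label{eqWindow}
\begin{gathered}
 \text{if }\|g\|_{L^2(J\cap I)}\le\|h\|_{L^2(3J\cap I)}+\rho^{-K-1}\text{ whenever }|J|=\rho^2,\\
 \text{then }\|g\|_{(\rho)}\lesssim\|h\|_{(\rho)}+\rho^{-1}.
\end{gathered}
\end{equation}

\begin{proposition}\label{propFar}
If $\gamma$ is small enough in terms of $K$ and $p$, and $\varepsilon$ is small, then the following hold for $\rho\ge1$, with constants independent of $I$.

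\textup{(i)} $\|Y_{\rho,\xi}\|_{(\rho)}\lesssim\xi^{-3}$ for $\rho^{-\nu/4}\le\xi\le1$.

\textup{(ii)} $\|\dot V_\rho\|_{(\rho)}\lesssim1$.

\textup{(iii)} If $\lambda\ge Ce^{-c\rho}$, at most $C\lambda^{-2\bar q}\NN^2$ integers $n\in I$ satisfy $\|w\|_{n,r}\ge\lambda\rho^{3/2}$ for some $r\in[\rho,2\rho]$.
\end{proposition}

\subsection{A virial inequality}
Let $k_\rho(t)^2=\rho^{-1}\int_{\rho/100}^{100\rho}(|w'|^2+\rho^{-2}|w|^2)\,dr$.

\begin{lemma}\label{lemVirial}
There are functions $m_\rho\ge0$ such that $\int_Im_\rho^{2\bar q}\lesssim\NN^2$ and
\[
 \int_Jk_\rho^2\lesssim\rho^2\inf_{3J}m_\rho^2+e^{-c\rho}\qquad\text{whenever }|J|=\rho^2 .
\]
If $|I|\le\rho^2$, then $\int_Ik_\rho^2\lesssim\rho^{2-2/\bar q}\NN^2$.
\end{lemma}

\begin{proof}
The function $\varrho(t)=\inf_n(2\log\frac1{\delta_n}+|t-n|)$ is Lipschitz, and large for small $\varepsilon$. Put $A(t)=\|w(t)\|_{H^1(\varrho,\varrho+1)}^2$. By the definition of $\delta_n$, $\int_n^{n+1}A\lesssim\varrho(n)^4e^{-\varrho(n)}$. Hence
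\begin{equation}\label{eqA}
 \sup_{|J|=|I|}\sum_{n\in J}\Bigl(\int_n^{n+1}A\Bigr)^{\bar q}\lesssim\NN^2 .
\end{equation}
Let $v=\zeta(r-\varrho(t))w$, where $\zeta$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. With $b=V[w]r^{-\nu}$, the function $i\partial_tv+v''+bf(v)$ is supported in $[\varrho,\varrho+1]$ and has $L^2$ norm $O(A^{1/2})$. Define
\begin{gather*}
 \phi=(1+r/\rho)^{-4},\qquad B_\rho=\rho^{-3}\int\phi|v|^2,\qquad G=2\rho\Im\int\phi'\bar vv',\\
 \tilde k_\rho^2=\rho^{-1}\int(1+r/\rho)^{-6}|v'|^2+\rho^{-3}\int(1+r/\rho)^{-8}|v|^2 .
\end{gather*}
The virial identities read $\rho^4\dot B_\rho=G+O(\rho A)$ and
\[
 \rho^{-1}\dot G=\int\bigl(4\phi''|v'|^2-\phi''''|v|^2\bigr)+\frac2p\int(2\phi'b'-\nu\phi''b)|v|^p+O(A/\rho).
\]
For $r\ge\varrho$ we have $-rV'\ge V/2$, so $-rb'\ge(\frac12+\nu)b$. Since $r\phi''\le5|\phi'|$ and $1+2\nu\ge5\nu$, the second integral is nonnegative. For the first one, Hardy's inequality gives $\int(\rho+r)^{-6}|v'|^2\ge\frac{49}4\int(\rho+r)^{-8}|v|^2$, and $80\cdot\frac{49}4>840$. Therefore
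\begin{equation}\label{eqMorawetz}
 \dot G\ge c\,\tilde k_\rho^2-CA .
\end{equation}

Let $\mathcal M(t)=e^{-|t|/(a\rho^2)}/(2a\rho^2)$ with $a\ge1$. As $\rho^4\mathcal M''\ast B_\rho=a^{-2}(\mathcal M\ast B_\rho-B_\rho)$, convolving \eqref{eqMorawetz} with $\mathcal M$ gives
\[
 B_\rho+ca^2\mathcal M\ast\tilde k_\rho^2\le\mathcal M\ast B_\rho+Ca^2\mathcal M\ast A .
\]
Splitting the integral at $r=32\rho$ shows that $B_\rho\le C\tilde k_\rho^2+\frac12B_{32\rho}$. For a large fixed $a$, the function $m_\rho^2=\mathcal M\ast\tilde k_\rho^2$ thus satisfies
\[
 B_\rho+m_\rho^2\le\tfrac12\mathcal M\ast B_{32\rho}+C\mathcal M\ast A .
\]
Take the translation invariant norm $\sup_{|J|=|I|}\|\cdot\|_{L^{\bar q}(J)}$, and then the supremum over $\rho\ge1$, which is finite. With \eqref{eqA}, this gives the bound on $m_\rho$.

When $\varrho+1\le\rho/100$, we have $k_\rho\lesssim\tilde k_\rho$. Otherwise the integral of $k_\rho^2$ over a unit time interval is $O(e^{-c\rho})$, by the definition of $\delta_n$. This gives the bound on $\int_Jk_\rho^2$. The last assertion follows by integrating \eqref{eqMorawetz} over $I$, using $|G|\lesssim1$, \eqref{eqA} and H\"older's inequality.
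\end{proof}

\subsection{Low frequencies}
Let $\xi_\rho=\rho^{-\nu/4}$ and $w_\rho=P_{\le\xi_\rho}w$. Set
\[
 e_\rho=\int_0^\infty(\chi_{10\rho}-\chi_{\rho/20})\bigl(|w_\rho'|^2+\rho^{-2}|w_\rho|^2\bigr)\,dr,\qquad S_\rho=\rho^{\frac12-q}e_\rho^{q/2}.
\]

\begin{lemma}\label{lemLow}
If $\gamma$ is small, then $\|S_\rho\|_{(\rho)}\lesssim\rho^{-c}$ for some $c>0$.
\end{lemma}

\begin{proof}
Up to $O(\rho^{-\infty})$ we have $e_\rho\lesssim\rho k_\rho^2$ and, by the equation and \eqref{eqShort}, $|\dot e_\rho|\lesssim(\xi_\rho+\rho^{-\nu})k_\rho^2$. On an interval $J$ of length $\rho^2$ it follows that $\sup_Je_\rho\lesssim\xi_\rho\int_Jk_\rho^2+O(\rho^{-\infty})$. With $m_J=\inf_Jm_\rho$, lemma~\ref{lemVirial} gives
\[
 \int_JS_\rho^2\le\rho^{1-2q}\sup_Je_\rho^\nu\int_Je_\rho\lesssim\rho^{2-\nu^2/4}m_J^{2q}+O(\rho^{-\infty}).
\]

If $\rho^2\le|I|$, cover $I$ by such subintervals with bounded overlap. Those with $m_J\le\rho^{-K-2}$ go into $h_2$. On the others $m_J^{2q}\le\rho^{4\gamma(K+2)}m_J^{2\bar q}$, so the sum of their integrals is $O(\rho^{4\gamma(K+2)-\nu^2/4}\NN^2)$.

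If $\rho^2\ge|I|$, we use $e_\rho\lesssim1$ and the last assertion of lemma~\ref{lemVirial} to get $\int_IS_\rho^2\lesssim\rho^{2-2/\bar q-2\nu}\NN^2$. The exponent is negative for small $\gamma$, since $1-1/q<\nu$.
\end{proof}

\begin{lemma}\label{lemPara}
Let $F_\rho=(\chi_\rho-\chi_{\rho/2})F(w)$. If $\rho$ is large and $\rho^{-1/2}\le\xi\le1$, then
\begin{multline*}
 \rho^{1/2}\|\jp{r/\rho}P_{>\xi}F_\rho\|_{L^2}\lesssim\xi^{-2}S_\rho+O(\rho^{-\infty})\\
 +\rho^{\frac12-q}\bigl(\|P_{>\xi}w\|_{L^2(\rho/4,4\rho)}+\|P_{>\xi_\rho}w\|_{L^2(\rho/4,4\rho)}\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Write $F_\rho=bf(w)$. By the equation $-\Delta V=|\psi|^p$, we have $|b|\lesssim\rho^{-q}$, $|b'|\lesssim\rho^{-q-1}$ and $|b''|\lesssim\rho^{-2q}$. Replacing $F_\rho$ by $G=bf(w_\rho)$ produces the last term of the statement.

Let $\Delta_hG(r)=G(r+h)-G(r)$. Since $Df$ is $\nu$--H\"older, for $|h|\le\rho/8$ we have
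\[
 \Delta_hG=b\,Df(w_\rho)\Delta_hw_\rho+hb'f(w_\rho)+O\bigl(\rho^{-q}|\Delta_hw_\rho|^q+\rho^{-2q}\jp h^2|w_\rho|^q\bigr).
\]
Integrate in $h$ against the kernel of $P_{\le\xi}$. The left-hand side gives $-P_{>\xi}G$. The first term gives $-b\,Df(w_\rho)P_{\le\xi_\rho}P_{>\xi}w$, and the second gives $0$ because the kernel is even. The remainder has norm $O(\jp h^2\rho^{-q}e_\rho^{q/2})$ in $L^2(\rho/4,4\rho)$. The other values of $h$ and $|r|$ contribute $O(\rho^{-\infty})$.
\end{proof}

\subsection{Proof of the far field estimates}

\begin{proof}[Proof of proposition~\ref{propFar}]
(i) Let $\rho$ be large and $\xi\ge\rho^{-\nu/2}$. Split $P_{>\xi}=P_++P_-$ according to the sign of the frequency. For $t\in I$, represent $P_+w$ by Duhamel's formula from the right end of $I$, and $P_-w$ from its left end. By \eqref{eqKato}, the free terms contribute $O(\xi^{-1})$ to the $L^2$ norm of $Y_{\rho,\xi}$.

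In the Duhamel integrals $\pm(s-t)\ge0$. By nonstationary phase, the kernel of $P_\pm e^{i(t-s)\partial_r^2}$ and its derivatives are then
\begin{equation}\label{eqEnss}
 O\bigl((r-r'+\xi|t-s|)^{-\infty}\bigr)\qquad\text{for }r\ge\rho,\quad r'\le\tfrac\rho2+\xi|t-s| .
\end{equation}
The source $\chi_{\rho/4}F$ therefore contributes $O(\rho^{-\infty})$ at each time.

The rest of the source is the sum of the $F_{\rho'}$ over $\rho'=2^j\rho\ge\rho/2$. By \eqref{eqKato} and the Cauchy--Schwarz inequality, the contribution of $F_{\rho'}$ is bounded in $L^2_t$ by $\xi^{-1}$ times the $L^2_t$ norm of the left-hand side in lemma~\ref{lemPara}. Times $|t-s|\ge\rho'^2$ contribute only $O(\rho'^{-\infty})$, again by nonstationary phase, so \eqref{eqWindow} applies at the scale $\rho'$. With lemma~\ref{lemLow} we obtain
\begin{equation}\label{eqRecursion}
 \|Y_{\rho,\xi}\|_{(\rho)}\lesssim\xi^{-3}+\xi^{-1}\sum_{\rho',\rho''}\rho'^{-\nu}\bigl(\|Y_{\rho'',\xi}\|_{(\rho'')}+\|Y_{\rho'',\xi_{\rho'}}\|_{(\rho'')}\bigr),
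\end{equation}
where $\rho''\in\{\rho'/4,\rho'/2,\rho',2\rho'\}$.

Consider the finite quantity
\[
 Z=\sup_{\rho\ge1,\ 0<\xi\le1}\xi^3\min(1,\xi\rho^{\nu/4})^{4(K+1)/\nu}\,\|Y_{\rho,\xi}\|_{(\rho)} .
\]
If $\rho\le\rho_0$ or $\xi\le\rho^{-\nu/2}$, the expression is bounded by a constant depending on $\rho_0$, because $\|Y_{\rho,\xi}\|_{(\rho)}\lesssim\rho^{K+1}$. Otherwise \eqref{eqRecursion} bounds it by $C+C\rho_0^{-\nu/4}Z$. Taking $\rho_0$ large gives $Z\lesssim1$.

(ii) Since $\partial_t|w|^p=-p|w|^\nu\Im(\bar ww'')$, an integration by parts gives
\[
 |\dot V_\rho|\lesssim\int_\rho^\infty r^{-q}\Bigl(|w'|^2+\frac{|w|^2}{r^2}\Bigr)\,dr\lesssim\sum_{\rho'=2^j\rho\ge\rho}\rho'^{-1/2}\bigl(S_{\rho'}+Y_{\rho',\xi_{\rho'}}\bigr).
\]
Now use (i) and lemma~\ref{lemLow}.

(iii) The mass localized at the scale $\rho$ is $O(\rho^3k_\rho^2)$, and its time derivative is $O(\rho k_\rho^2)$. Hence
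\[
 \|w\|_{n,r}^2\lesssim\rho\int_n^{n+\rho^2}k_\rho^2\lesssim\rho^3\inf_{[n-1,n+1]}m_\rho^2+e^{-c\rho},
\]
and Chebyshev's inequality concludes the proof.
\end{proof}

\section{Radiation by zeros}\label{secZeros}

This section concerns only the free equation. Fix a finite set $\mathcal F\subset(0,1)$. We consider a sequence $R\to\infty$ and a sequence of solutions of $i\partial_tU+U''=0$ of the form
\begin{equation}\label{eqU}
\begin{gathered}
 U=c_*e^{it-(r-R)}+U_s,\\
 U_s=\sum_{\lambda\in\mathcal F}\alpha_\lambda e^{i\lambda t-\sqrt\lambda(r-R)}+\alpha_0+\alpha_0'(r-R),
\end{gathered}
\end{equation}
whose coefficient vector satisfies $1\lesssim|\alpha|\lesssim R^2$. Let $r_1=R-C_1\log R$, with $C_1$ so large that $|U_s|\le R^{-1}e^{R-r}$ for $r\le r_1$ and $|\Im t|\le1$. Fix $A_0\in C_c^\infty(1,2)$, nonnegative and not identically zero.

\begin{proposition}\label{propZeros}
There is a countable set $\mathcal E_2$, independent of the above data, such that for $p\notin\mathcal E_2$ the following holds. There exist $B\ge1$, a bounded sequence $t_0$ and a sequence $x_0\in(r_1,2R)$ such that, with $S$ as in lemma~\ref{lemResolvent}, $\ell=R^{-B}$, $A(k)=\ell A_0(\ell k)e^{-ikx_0}$ and
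\[
 \Psi(t,r)=\int A(k)\bigl(e^{ikr}-S(k)e^{-ikr}\bigr)e^{-ik^2(t-t_0)}\,dk,
\]
the sequence $\int_\R\int_{r_1}^\infty\chi_{2R}\,r^{-q}f(U)\,\overline\Psi\,dr\,dt$ is not $O(R^{-\infty})$.
\end{proposition}

To avoid repeated extractions, we fix a free ultrafilter on the set of indices and understand all bounds and limits in this section along it. A sequence is \emph{negligible} if it is $O(R^{-\infty})$. Otherwise its modulus is at least $R^{-C}$ for some $C$.

\subsection{Model singularities}
Let $H_m(t,y)=e^{it\partial_y^2}y^m$ and $d=(y^4+t^2)^{1/4}$. One has $H_m=\prod_j(y-\zeta_j\sqrt{-2it})$, where the $\zeta_j$ are the real simple zeros of a Hermite polynomial. For real $(t,y)$ it follows that $|H_m|\gtrsim d^m$ if $m$ is even, and $|H_m/y|\gtrsim d^{m-1}$ if $m$ is odd. Set
\[
 \Psi_0(t,y)=\int A_0(k)e^{iky-ik^2t}\,dk,\qquad\Gamma_m(q)=\lim_{T\to\infty}\iint\chi(t/T)\,|H_m|^{q-1}H_m\,\overline{\Psi_0}.
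\]

\begin{lemma}\label{lemGamma}
For $m\ge2$ the limit exists, and $\Gamma_m$ has finitely many zeros in $(1,\frac43)$.
\end{lemma}

\begin{proof}
We may replace $\Psi_0$ by its part having the parity of $H_m$ in $y$. Allow $q\in\mathbb C$, with $\Re q>-2$ when $m$ is odd. In the odd case the integrand is $|y|^{q+1}$ times a function that is smooth away from the origin.

Decompose the region $d\gtrsim1$ into smooth dyadic pieces. By integration by parts in $t$, the piece $d\sim2^j$ is $O(2^{-jN})$ for every $N$. The same argument, with the rapid decay of $\Psi_0$ for $|y|\gg\jp t$, shows that the cut-off $\chi(t/T)$ changes the sum by $O(T^{-\infty})$. So this region gives a holomorphic function of $q$, which for odd $m$ is $O((q+2)^{-1})$ as $q\searrow-2$.

Near the origin, $\Psi_0=\sum_{j\le m}\phi_jH_j+O(d^{m+2})$ with $j\equiv m$ modulo $2$, and $m!\,\phi_m=\int(ik)^mA_0\ne0$. In parabolic polar coordinates, the $j$th term continues meromorphically, with only a simple pole at $mq+j+3=0$. The remainder is holomorphic for $m\Re q+m+5>0$. For $j=m$ the angular factor is the integral of $|H_m|^{q+1}$ over $\{d=1\}$, which is positive for real $q$. If $m\ne3$, $\Gamma_m$ thus has a pole at $q=-1-3/m$. If $m=3$, this term grows like $(q+2)^{-2}$ as $q\searrow-2$, while all the others are $O((q+2)^{-1})$. In both cases $\Gamma_m\not\equiv0$.
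\end{proof}

We let $\mathcal E_2$ consist of the rational numbers and of those $p\in(2,\frac73)$ for which $\Gamma_m(p-1)=0$ for some $m\ge2$.

\subsection{Structure and existence of zeros}
Let $\mathfrak n(x)$ be the Euclidean norm of the coefficients of $U(t,x+y)$ in the basis $e^{it-y}$, $e^{i\lambda t-\sqrt\lambda y}$, $1$, $y$. For $x\in[r_1,4R]$ we have $\mathfrak n(x)\le R^C$. As $U(t,\cdot)$ solves a fixed linear differential equation of order $|\mathcal F|+3$, for real $t$
\begin{equation}\label{eqJet}
 \mathfrak n(x)\asymp\sum_{j\le|\mathcal F|+2}|\partial_r^jU(t,x)| .
\end{equation}

\begin{lemma}\label{lemLocal}
Assume that $U(t_0,x)/\mathfrak n(x)$ is negligible, and centre the coordinates $(t,y)$ at $(t_0,x)$. On a polydisc of radius $R^{-C}$, the function $U/\mathfrak n(x)$ differs negligibly from a holomorphic function
\[
 U_1=b\bigl(H_m+O(R^{C}(|y|+|t|^{1/2})^{m+1})\bigr),
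\]
where $m\ge1$ and $b$ is not negligible.

If $m$ is odd, then $U_1=(y-X(t)-ih(t))U_2$, where $U_2$ is holomorphic with leading term $bH_m/y$, and $X,h$ are real analytic and vanish at $0$. Up to a negligible error, either $h=0$, or $h=h_lt^l(1+O(R^C|t|))$ with $l\ge1$ and $h_l$ not negligible.

Drop these errors, and let $X=0$ if $m$ is even. Then for real $|t|,|y|\le R^{-C'}$,
\begin{equation}\label{eqConormal}
 \bigl|\partial_t^j\bigl[f(U_1(t,y+X(t)))\bigr]\bigr|\le C_j|t|^{-j}.
\end{equation}
\end{lemma}

\begin{proof}
The Taylor series of $U/\mathfrak n(x)$ has the form $\sum b_jH_j$. By \eqref{eqJet} there is a first coefficient $b=b_m$ that is not negligible. Dropping the earlier ones gives $U_1$.

We have $U_1(s^2,s\zeta)/(bs^m)=H_m(1,\zeta)+O(R^Cs)$, and the zeros of $H_m(1,\cdot)$ are simple. The zeros of $U_1(t,\cdot)$ near $0$ are therefore $\zeta_j\sqrt{-2it}+O(R^C|t|)$. For odd $m$, the root $\zeta(s)$ close to $0$ is odd in $s$. So $s\zeta(s)$ is a holomorphic function $X+ih$ of $t=s^2$ on a disc of radius $R^{-C}$, and we can factor it out.

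If all the Taylor coefficients of $h$ are negligible, then $h$ is negligible on a disc $R$ times smaller. Otherwise we drop those preceding the first one that is not.

Let $U_2=U_1$ for even $m$. By the lower bounds on $H_m$ and Cauchy's estimates, $|(\partial_t+X'\partial_y)^jU_2|\lesssim d^{-2j}|U_2|$ at real points. Also $|h^{(j)}|\lesssim|t|^{-j}|y-ih|$. The chain rule gives \eqref{eqConormal}.
\end{proof}

We shall use twice the classical fact that a nonzero real function $\sum_jP_j(y)e^{\mu_jy}$, with polynomials $P_j$ and real $\mu_j$, has fewer than $\sum_j(1+\deg P_j)$ real zeros.

\begin{lemma}\label{lemWinding}
There is a real zero $(t_0,x_0)$ of $U$ such that $t_0$ is bounded, $x_0\in(r_1+1,2R-1)$, $\mathfrak n(x_0)$ is not negligible, and at which either $m\ge2$, or $m=1$ and $h$ is not negligible.
\end{lemma}

\begin{proof}
There is $x_1=R+O(\log R)$, with $x_1-r_1\to\infty$, at which the coefficient vector of $U_s(t,x_1+y)$ has norm $c_*e^{R-x_1}$. Divided by this number, $U(t,x_1+y)$ converges to a free solution $U_\infty$, which is the sum of $e^{it-y}$ and of a nonzero combination of the other basis functions. On a line $y=y_-\ll0$ the term $e^{it-y}$ dominates. On a line $y=y_+\gg0$ a term of frequency $\lambda<1$ dominates. Hence $\arg U_\infty(t,y_+)-\arg U_\infty(t,y_-)$ is unbounded in $t$.

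Let $\Theta(t)$ be the variation of the argument of $U_\infty(t,\cdot)$ along the segment $[y_-,y_+]+i0$. It is bounded in $t$, by the bound on the number of zeros of the real and imaginary parts. The difference of the two quantities lies in $2\pi\mathbb Z$ up to a constant, so it must jump. Thus there is a real zero of $U_\infty$ across which the number of nearby roots in $\{\Im y>0\}$ changes.

Apply lemma~\ref{lemLocal} to the constant sequence $U_\infty$. Half of the roots with $\zeta_j\ne0$ lie in each half-plane, both before and after that time. So $m$ is odd and $h$ changes sign. This real zero is therefore isolated and has nonzero index. Consequently $U$ has real zeros $(t_0,x_0)$ converging to it in the shifted coordinates.

Let $P$ be the Weierstrass polynomial in $y$ of $U$ near this point, and let $\mathrm{Res}(t)$ be the resultant of $P(t,y)$ and $\overline{P(\bar t,\bar y)}$. It is holomorphic on a fixed disc and converges to the corresponding resultant for $U_\infty$. The latter is not identically zero, by the above description of the roots. Now suppose that $m=1$ at $(t_0,x_0)$ and that $h$ is negligible. Then $|\mathrm{Res}|\lesssim|h|$ is negligible on an interval of length $R^{-C}$ around $t_0$. All the derivatives of $\mathrm{Res}$ at $t_0$ then tend to $0$, a contradiction.
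\end{proof}

\subsection{Proof of the emission estimate}

\begin{proof}[Proof of proposition~\ref{propZeros}]
Take $(t_0,x_0)$ from lemma~\ref{lemWinding} and translate time so that $t_0=0$. Below, $\epsilon>0$ is chosen small and then $B$ large. The exponents $C$ depend on neither.

\emph{Localization.}
Call a sequence $x\in[r_1,4R]$ a near zero if $U(0,x)/\mathfrak n(x)$ is negligible. Up to negligible differences, there are finitely many near zeros. Indeed the sets $\{x:|U(0,x)|^2\le s^2\mathfrak n(x)^2\}$ have a number of components bounded independently of $s$. Too many near zeros would thus give an interval of length $R^{-C}$ on which $U(0,\cdot)/\mathfrak n$ is negligible. All the derivatives would be negligible there by interpolation, contrary to \eqref{eqJet}.

Outside $R^{-C}$--neighbourhoods of the near zeros, the minimum of $|U(0,\cdot)|/\mathfrak n$ is not negligible. For large $B$, the bound \eqref{eqConormal} therefore holds there for $U/\mathfrak n$, with $X=0$ and $|t|\le2\ell^{1/2}$. Around each near zero we use lemma~\ref{lemLocal} and a smooth cut-off in $y-X(t)$.

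The times $|t|\ge\ell^{1/2}$ contribute negligibly, by nonstationary phase in $k$. On a dyadic piece of $\ell^{2-\epsilon}\le|t|\le2\ell^{1/2}$, we integrate by parts in $t$ at fixed $k$ and fixed $y-X(t)$. The phase $k^2t\mp kX(t)$ has derivative of order $\ell^{-2}$, so by \eqref{eqConormal} each step gains a factor $\ell^2/|t|\le\ell^\epsilon$. These pieces are negligible too.

We may thus insert the factor $\chi(t/\ell^{2-\epsilon})$. On its support the term containing $S$ is negligible, because $r+x_0\ge R$. The other term is $\Psi_0(t/\ell^2,y/\ell)$ with $y=r-x_0$, and it is negligible for $|y|\ge\ell^{1-2\epsilon}$. Only the zero $(0,x_0)$ remains. We divide the integral by $x_0^{-q}f(\mathfrak n(x_0)b)$, which is not negligible.

\emph{The case $m\ge2$.}
By lemma~\ref{lemLocal} and scaling, the integral equals
\[
 \ell^{mq+3}\bigl(\Gamma_m(q)+o(1)+O(R^C\ell^{1-C\epsilon})\bigr).
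\]
This is not negligible, as $p\notin\mathcal E_2$.

\emph{The case $m=1$.}
In the variable $y-X(t)$, still called $y$, the spatial integral is $G(t,h(t))$, where $G(t,h)=\int f(y-ih)E(t,y)\,dy$. Here $E$ is smooth and compactly supported in $y$, and it satisfies $|E|\lesssim1$, $|\partial_yE|\lesssim1/\ell$ and
\[
 E(t,0)=\overline{\Psi_0(t/\ell^2,0)}+O(R^C\ell^{1-\epsilon}).
\]
Since $1<q<2$, the function $G$ is $C^2$ in $h$. Moreover $\partial_h^3f(y-ih)$ is even in $(y,h)$ and homogeneous of degree $q-3\in(-2,-1)$. Hence $\partial_h^3G=\mathrm{const}\,|h|^{q-2}E(t,0)+O(\ell^{q-2})$, and
\[
 G(t,h)=\sum_{j=0}^2\frac{h^j}{j!}\,\partial_h^jG(t,0)+c_q\,h|h|^qE(t,0)+O(|h|^3\ell^{q-2}).
\]
Testing this formula with an even $E$ identifies $c_q=-i\int_\R\bigl((y^2+1)^{\nu/2}-|y|^\nu\bigr)\,dy\ne0$.

The first three terms are superpositions of $e^{ik^2t-ikX(t)}$ with smooth amplitudes. Their integrals against $\chi(t/\ell^{2-\epsilon})$ are negligible, as above. Since $|h(t)|/\ell\le R^C\ell^{1-\epsilon}$, the other two terms give
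\[
 c_q\,h_l|h_l|^q\,\ell^{2lp+2}\Bigl(\int_\R t^l|t|^{lq}\,\overline{\Psi_0(t,0)}\,dt+o(1)\Bigr).
\]
As $lp$ is not an integer, the last integral is a nonzero multiple of $\int A_0(k)k^{-2lp-2}\,dk>0$.
\end{proof}

\section{A lower bound on the radiation}\label{secLower}

From now on $p\notin\mathcal E=\mathcal E_1\cup\mathcal E_2$. Given $\theta>0$ and $\delta=e^{-R}$, we use the scales
\[
 L=\delta^{-\theta},\qquad\sigma=L^{-30},\qquad\xi=\sqrt\sigma/10,\qquad M=\xi^{-4/\nu},\qquad T=M^2 .
\]
The waves crossing $r\sim L$ during an interval $I$ are measured by
\[
 g_L^\pm=\int_L^{2L}\mathfrak m^\pm_r(i\partial_t)\bigl(1_I\,[\partial_r^2,\chi_L]P_{>1}w\bigr)(\cdot,r)\,dr,
\]
where $\mathfrak m_r^\pm(\lambda)=1_{\lambda>0}(1-\chi(\lambda))e^{\pm i\sqrt\lambda\,r}$. The $j$th derivative of this multiplier is $O(L^j)$. By \eqref{eqWindow} and proposition~\ref{propFar},
\begin{equation}\label{eqg}
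 \|g_L^\pm\|_{(L)}\lesssim1+\|Y_{L,1}\|_{(L)}\lesssim1 .
\end{equation}

\begin{proposition}\label{propLower}
Let $\theta$ be small enough and $0<\gamma\le\theta$. Assume that $\varepsilon$ and $\delta$ are small enough, that \eqref{eqEnvelope} holds, that $\delta_n\ge\delta$ for $n=0$, and that $I\supset[-T,T]$. Then at least one of the following conditions fails:
\begin{gather}
 \bigl\|\jp t^{-1}\bigl(|g_L^+|+|g_L^-|+|\dot V_L|\bigr)\bigr\|_{L^2(-T,T)}\le\delta^{q+\gamma},\label{H1}\\
 \|Y_{M,\xi}\|_{L^2(-T,T)}\le T\delta^q,\label{H2}\\
 \|w\|_{0,r}<\delta r^2\quad\text{for every }r\ge L.\label{H3}
\end{gather}
\end{proposition}

We argue by contradiction, along a sequence of solutions with $\varepsilon,\delta\to0$ that satisfy all three conditions. By the symmetries we may take $\vartheta(0)=0$ and $\kappa(0)=1$. The rescaling changes the boxes, the cut-offs and the constants in the hypotheses by bounded factors, and $C_0$ by a factor close to $1$, which is harmless.

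We write $X\lap X'$ when $X\le L^CX'$. In this section \emph{the exponents $C$ and $c>0$ do not depend on $\theta$}. Only finitely many of them occur, and we choose $\theta$ so small that each product $L^C\delta^c$ below is at most $\sigma$.

Let $z=e^{-it}w-Q$. For $|t|\le2T$, proposition~\ref{propCore} gives $|\kappa-1|+|\vartheta-t|\lap\delta^\beta$, and hence
\begin{align}
 \|z\|_{t,r}&\lap e^{-r-\beta(R-r)}&&\text{for }r\le R,\label{eqIn}\\
 \|w\|_{t,r}&\lesssim e^{-r}+\delta\jp t^{1/2}r^2&&\text{for }r\le2T.\label{eqOut}
\end{align}
By \eqref{eqSup}, $|z|\le\delta^c$ in this region. Also $V_L\le\delta^c$, by \eqref{eqSup} and \eqref{eqRough} for $r\le\delta^{-1/4}$ and by the mass bound beyond. Local conservation of mass bounds the $L^\infty_tL^2_r$ norm on a box by the norms of the neighbouring boxes. The Gagliardo--Nirenberg inequality then gives
\begin{equation}\label{eqFbox}
 \|F(w)\|_{L^2((t,t+1)\times(r-1,r))}\lap(e^{-r}+\delta)^q\qquad\text{for }|t|\le T,\ 3\le r\le T.
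\end{equation}

The argument is divided into three claims. For a finite set $\Sigma'$, let $\Pi(\Sigma',\sigma')=\sum_{\tau\in\Sigma'}\chi((i\partial_t-\tau)/\sigma')$.

\begin{claim}\label{claimSpectrum}
There are a finite set $\Sigma_*\ni0$ and a constant $C_*$, independent of $\delta$, such that $z_*=\Pi(\Sigma_*,C_*\sigma)(\chi_Mz)$ satisfies
\[
 \|z-z_*\|_{L^2(|t|\le T/C_*;\,H^1(0,M))}\lap\delta^q .
\]
\end{claim}

\begin{proof}[Proof of claim~\ref{claimSpectrum}]
All the multipliers in $t$ below have kernels concentrated on $|t|\lesssim M^{3/2}$. Bounds valid for $|t|\le cT$ thus pass through them, on half the interval and up to $O(\delta^\infty)$.

We first check that
\begin{equation}\label{eqComm}
 \bigl\|(1-\chi(2i\partial_t/\sigma))\,[\partial_r^2,\chi_M]w\bigr\|_{L^2(|t|\le T/2;\,L^2)}\lap\delta^q .
\end{equation}
For $P_{>\xi}w$ this follows from \eqref{H2}. For $P_{\le\xi}w$, the symbol of $i\partial_t+\partial_r^2$ has modulus at least $\sigma/4$ at the frequencies involved. We invert it and use \eqref{eqFbox}.

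Let $V^L$ be defined like $V$, with an extra factor $\chi_L(s)$ in the integral. Set
\[
 \mathcal G(y,v)=(V^L[Q+y]+v)\,r^{-\nu}f(Q+y)-F(Q)-F'(Q)y .
\]
Then $\D z=-\mathcal G(z,V_L)$ for $r\le L$. By \eqref{eqFbox},
\begin{equation}\label{eqCut}
 \D(\chi_Mz)=-1_{r\le L}\,\mathcal G(z,V_L)+e^{-it}[\partial_r^2,\chi_M]w+h,\qquad\|e^{r/M}h\|_{L^2(|t|\le T;L^2)}\lap\delta^q .
\end{equation}
The derivative $Df$ is H\"older continuous, and $|z-y|\le r^{1/2}\|z-y\|_{H^1}$ near the origin. Hence, if $|y|+|v|\lap\delta^c$ for $r\le2L$ and $\|y\|_{H^1}\lesssim1$, we have with a smaller $c$
\begin{equation}\label{eqLip}
 \|\mathcal G(z,v)-\mathcal G(y,v)\|_{L^2(0,L)}\lap\delta^c\|z-y\|_{H^1(0,2L)}+\delta^2 .
\end{equation}

Fix an integer $n\ge p/\beta$. Let $\Sigma_0=\Sigma$ be given by lemma~\ref{lemResolvent}, and let $\Sigma_{j+1}$ be the set of sums of $2n$ elements of $\Sigma_j$. Put $\Pi_j=\Pi(\Sigma_j,(5n)^j\sigma)$, $z_j=\Pi_j(\chi_Mz)$ and $v_j=\Pi_jV_L$. By \eqref{H1}, $\|V_L-v_j\|_{L^2(|t|\le T/2)}\lap\delta^q$. The function $z_j$ is entire in $t$. By \eqref{eqIn} and \eqref{eqOut}, for $|\Re t|\le T/2$ and $|\Im t|\le1$,
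\begin{equation}\label{eqRatio}
 |z_j|\lap Qe^{-\beta(R-r)}\quad\text{for }r\le R,\qquad|Q+z_j|\lap\delta\quad\text{for }R\le r\le2L .
\end{equation}
Near $r=0$ we have used that $\|z_j''\|_{L^2(0,1)}\lap\delta^\beta$, which follows from the equation and \eqref{eqFeta}.

In $\mathcal G(z_j,v_j)$, replace $f(Q+z_j)$ and $|Q+z_j|^p$ by their Taylor polynomials of degree $n-1$ in $(z_j,\bar z_j)$ on $(0,R)$, and by $0$ beyond $R$. The Taylor remainders are $O(Q^q|z_j/Q|^n)$ and $O(Q^p|z_j/Q|^n)$. By \eqref{eqRatio}, the total error is $\lap\delta^q$. What remains is a polynomial of degree at most $2n$ in $(z_j,\bar z_j,v_j)$ with time-independent coefficients. It is therefore annihilated by $1-\Pi_{j+1}$.

Now apply $(1-\Pi_{j+1})\mathcal R(i\partial_t)$ to the system formed by \eqref{eqCut} and its conjugate. Let $E_j$ be the norm of $z-z_j$ in $L^2(|t|\le2^{-j-1}T;H^1(0,M))$. By lemma~\ref{lemResolvent}, \eqref{eqComm} and \eqref{eqLip},
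\[
 E_{j+1}\lap\delta^cE_j+\delta^q .
\]
Since $E_0\lap1$, the claim follows after $\lceil q/c\rceil$ steps.
\end{proof}

\begin{claim}\label{claimProfile}
Let $w_*=e^{it}(Q+z_*)$ and $\omega(r)=e^{-r}+\delta r^2$. There is a sequence $U$ of the form \eqref{eqU}, with $1\lesssim|\alpha|\lesssim R^2$, such that
\[
 \|w_*(t)-\delta U(t)\|_{H^1(r-1,r)}\lesssim L^{-13}\omega(r)
\]
for $R/2+1\le r\le2L$, $|\Re t|\le L^2$ and $|\Im t|\le1$.
\end{claim}

\begin{proof}[Proof of claim~\ref{claimProfile}]
For $r\le M$ we have $w_*=\sum_{\lambda\in1-\Sigma_*}e^{i\lambda t}w_\lambda$, where $w_\lambda$ is an average of $e^{-i\lambda t}w$ over times of order $1/\sigma$. By \eqref{eqOut}, $\|\partial_tw_\lambda\|_{H^1(r-1,r)}\lesssim\sigma^{1/2}\omega(r)$ at the times considered. As $\sigma^{1/2}L^2=L^{-13}$, it is enough to describe $w_\lambda$ at $t=0$. There, the equation and \eqref{eqFbox} give
\[
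 \|w_\lambda''-\lambda w_\lambda\|_{L^2(r-1,r)}\lesssim\sigma^{1/2}\omega(r)\qquad\text{for }R/2\le r\le M .
\]
We obtain the following on $[R/2,2L]$, up to $O(L^{-13}\omega)$.

If $\lambda\ge1$, compare $w_\lambda$ with $c_*e^{-r}$ when $\lambda=1$ and with $0$ otherwise. By \eqref{eqIn} the difference is $\lap\delta^c\omega$ at $r=R/2$. By the maximum principle on $[R/2,M]$ it is $O(\sigma^{1/2}r\omega)$ for $r\le2L$.

If $0<\lambda<1$, use variation of constants, integrating the growing mode from $M$ and the decaying mode from $R$. This gives $w_\lambda=\delta\alpha_\lambda e^{-\sqrt\lambda(r-R)}$.

If $\lambda=0$, Taylor's formula at $R$ gives $w_0=\delta(\alpha_0+\alpha_0'(r-R))$.

If $\lambda<0$, we integrate the equation of $\chi_Mw$ from infinity, with the multiplier $\sin(k(s-r))/k$, where $k^2=i\partial_t$ is close to $-\lambda$. By \eqref{eqFbox} and \eqref{eqComm}, $\|w_\lambda\|_{H^1(r-1,r)}\lap(e^{-r}+\delta)^q$. So $w_\lambda$ can be discarded.

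This defines $U$. By \eqref{eqOut} at $r=R$ and claim~\ref{claimSpectrum}, $|\alpha|\lesssim R^2$. For the lower bound, let $r_*$ achieve the maximum that defines $\delta_0$. By \eqref{H3}, $r_*<L$. By the choice of $C_0$, $\|z\|_{0,r_*}\gtrsim\omega(r_*)$, so \eqref{eqIn} forces $r_*\ge R/2+1$. Hence $\|\delta U_s\|_{0,r_*}\gtrsim\omega(r_*)$. As $\|\delta U_s\|_{0,r}\lesssim|\alpha|\,\omega(r)$ for every $r$, we get $|\alpha|\gtrsim1$.
\end{proof}

\begin{claim}\label{claimPairing}
If $\Psi$ is associated with $U$ by proposition~\ref{propZeros}, then
\[
 \int_\R\int_{r_1}^\infty\chi_{2R}\,r^{-q}f(U)\,\overline\Psi\,dr\,dt=O(\delta^\gamma).
\]
\end{claim}

\begin{proof}[Proof of claim~\ref{claimPairing}]
With $(a,b)$ from lemma~\ref{lemResolvent}, define
\[
 \Phi=\int A\,a\,e^{-ik^2(t-t_0)}\,dk+e^{2it}\,\overline{\int A\,b\,e^{-ik^2(t-t_0)}\,dk}.
\]
Then $\D(e^{-it}\Phi)=0$, $|\Phi|\lesssim1$ and $\Phi=\Psi+O(e^{-\nu r/4})$. By nonstationary phase, both integrals are $O((\ell/|t-t_0|)^N)$ for every $N$ when $|t-t_0|\ge C\ell(R+r)$. In particular $|\Phi|\lesssim\jp t^{-2}$ for $r\le R$, and the times $|t|\ge L^2$ contribute $O(\delta^\infty)$ to all the integrals below.

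The operator $\D$ is symmetric for the real inner product, so $\Re\iint e^{it}\D(\chi_Lz)\overline\Phi=0$. Up to $O(\delta^\infty)$, this says that
\[
 \Re\iint\chi_L\,e^{it}\,\D z\,\overline\Phi=-\Re\iint[\partial_r^2,\chi_L]w\,\overline\Psi .
\]
On the right, $P_{\le1}w$ contributes $O(\delta^\infty)$ by frequency separation. By Plancherel's theorem, the rest is the pairing of $g_L^-$ with $\int Ae^{-ik^2(t-t_0)}dk$ and of $g_L^+$ with $-\int ASe^{-ik^2(t-t_0)}dk$. These functions are $O(\jp t^{-\infty})$, so the right-hand side is $O(\delta^{q+\gamma})$ by \eqref{H1}.

\emph{The region $r\le r_1$.}
Here $\D z=-\mathcal G(z,V_L)$. We make three replacements. By \eqref{H1}, replacing $V_L$ by $v=\chi(i\partial_t)V_L$ costs $O(\delta^{q+\gamma})$. By \eqref{eqLip} and claim~\ref{claimSpectrum}, replacing $z$ by $z_*$ costs $\lap\delta^{q+c}$. Restricting the integral that defines $V^L$ to $s\le r_1$ costs $\lap\delta^p$.

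By \eqref{eqRatio} and claim~\ref{claimProfile}, $|z_*|\le Q/2$ for $r\le r_1$ on the rectangle $|\Re t|\le L^2$, $|\Im t|\le1$. The resulting expression thus extends to a bounded holomorphic function on this rectangle. For each of the two terms of $\overline\Phi$, move the time contour to the horizontal side on which that term is $O(e^{-1/(2\ell^2)})$. The vertical sides contribute $O(\delta^\infty)$ by nonstationary phase. Since $\ell\le1/R$, the whole region contributes $O(\delta^{q+\gamma})$.

\emph{The region $r\ge r_1$.}
Here
\[
 -e^{it}\D z=F(w)-e^{it}\bigl(F(Q)+F'(Q)z_*\bigr)-e^{it}F'(Q)(z-z_*).
\]
The middle term has bounded time frequencies, so it is orthogonal to $\Phi$. The last term is $\lap\delta^{q+\nu}$ in $L^2$.

In the first term, $V[w]=a_*/r+O(\delta^c)$ with $a_*=\int_0^\infty Q^ps^{-\nu}\,ds>0$. Replacing $V[w]$ by $a_*/r$ and $w$ by $w_*$ costs $\lap\delta^{q+c}$. By claim~\ref{claimProfile}, replacing $w_*$ by $\delta U$ costs $O(L^3L^{-13}(\delta L^2)^q)=O(L^{-7}\delta^q)$. We may also replace $\Phi$ by $\Psi$. Thus
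\[
 \Re\int_\R\int_{r_1}^\infty\chi_L\,r^{-q}f(U)\,\overline\Psi\,dr\,dt=O(\delta^\gamma).
\]
The same argument with $iA$ in place of $A$ gives the imaginary part.

Finally, for $r\ge2R$ the function $f(U)$ differs by $O(e^{-cr})$ from $f(\alpha_0+\alpha_0'(r-R))$, which does not depend on $t$. Since $\int\Psi\,dt=0$ and $\int|\Psi|\,dt\lesssim r$, we can replace $\chi_L$ by $\chi_{2R}$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{propLower}]
Since $\delta^\gamma=e^{-\gamma R}=O(R^{-\infty})$, claim~\ref{claimPairing} contradicts proposition~\ref{propZeros}.
\end{proof}

\section{Asymptotic stability}\label{secEnd}

\subsection{Decay of the tail}
Fix $\theta$ as in proposition~\ref{propLower}, small enough that $T\le1/\delta$. Take $K=3/\theta$, and then $\gamma\le\theta/4$ as in proposition~\ref{propFar}.

\begin{proposition}\label{propSum}
If $\varepsilon$ is small enough, then $\sum_{n\in\mathbb Z}\delta_n^{2q+3\gamma}\lesssim1$.
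\end{proposition}

\begin{proof}
Call $n$ a \emph{peak} if $\delta_n>0$ and $\delta_m\le2\delta_n\jp{m-n}^{1/2}$ for every $m$. If $\delta_m>0$ and $m$ is not a peak, move to an integer that violates this inequality, and repeat. The value at least doubles at each step, so we reach a peak $n$. As $\jp{a+b}\le\jp a\jp b$, it satisfies $\delta_m\le\delta_n\jp{m-n}^{-1/2}$. Since $q>1$, the sequence $\jp n^{-q}$ is summable. The quantity \eqref{eqN} therefore satisfies, for $|I|\ge3$,
\begin{equation}\label{eqPeaks}
 \NN^2\lesssim1+\sup_{|J|=|I|/3}\ \sum_{\text{peaks }n\in J}\delta_n^{2q+3\gamma}.
\end{equation}

Fix $J$ and take $I=3J$. For dyadic $\delta\lesssim\varepsilon$, consider the peaks $n\in J$ with $\delta\le\delta_n<2\delta$. If $T>|J|$, there are at most $2T\le2/\delta$ of them, so these levels contribute $O(1)$ in total. If $T\le|J|$, proposition~\ref{propLower} applies at each such peak after a translation in time. One of its three conditions then fails, and we count each possibility.

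For \eqref{H1}, split the function as $h_1+h_2$ according to \eqref{eqg} and proposition~\ref{propFar}\,(ii). The part $h_2$ is $O(L^{-K})=O(\delta^3)$ in the norm of \eqref{H1}, while $\sum_n\|\jp{t-n}^{-1}h_1\|_{L^2}^2\lesssim\NN^2$. So \eqref{H1} fails for $O(\delta^{-2q-2\gamma}\NN^2)$ integers.

In the same way, by proposition~\ref{propFar}\,(i), condition \eqref{H2} fails for $O(\xi^{-6}T^{-1}\delta^{-2q}\NN^2)$ integers.

For \eqref{H3}, apply proposition~\ref{propFar}\,(iii) with $\lambda=\delta\rho^{1/2}$ and sum over $\rho=2^jL\ge L$. This condition fails for $O(L^{-1}\delta^{-2\bar q}\NN^2)$ integers.

The level $\delta$ thus contains $O(\delta^{-2q-2\gamma}\NN^2)$ peaks, and contributes $O(\delta^\gamma\NN^2)$ to \eqref{eqPeaks}. Summing over $\delta$ gives $\NN^2\lesssim1+\varepsilon^\gamma\NN^2$. As $\NN$ is finite, $\NN\lesssim1$ for small $\varepsilon$. We conclude by letting $|I|\to\infty$.
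\end{proof}

\subsection{Proof of the convergence}

\begin{proof}[Proof of theorem~\ref{thmMain}]
By proposition~\ref{propSum}, $\delta_n\to0$. For each fixed $\delta>0$, condition \eqref{eqEnvelope} therefore holds when centred at any large integer. Proposition~\ref{propCore} and \eqref{eqSup} give, as $t\to\infty$,
\begin{equation}\label{eqLocal}
 \|\eta\|_{t,r}\to0\ \text{ for each }r,\qquad\eta(t)\to0\ \text{ locally uniformly},\qquad\int_t^{t+1}|\dot\kappa|\to0 .
\end{equation}

If $\hat\phi\in C_c^\infty(\R\setminus\{0\})$, then $(F(w),e^{it\partial_r^2}\phi)=O(t^{-q})$ by \eqref{eqShort}, and this is integrable. Hence $e^{-it\partial_r^2}w(t)$ converges weakly in $H^1$ to some odd function $w_+$. Set $v=\eta-e^{it\partial_r^2}w_+$.

Fix $\xi\in(0,1)$ and write $P_{>\xi}=P_++P_-$ as before. We have
\begin{align*}
 P_+\bigl(w(t)-e^{it\partial_r^2}w_+\bigr)&=-i\int_t^\infty P_+e^{i(t-s)\partial_r^2}F\,ds,\\
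 P_-\bigl(w(t)-e^{it\partial_r^2}w(0)\bigr)&=i\int_0^tP_-e^{i(t-s)\partial_r^2}F\,ds .
\end{align*}
By \eqref{eqEnss} and \eqref{eqShort}, the integrands have norm at most $C_\xi(\rho+|t-s|)^{-q}$ in $H^1(\rho,\infty)$. A free wave with negative frequencies tends to $0$ in $H^1(\rho,\infty)$. Thus
\[
 \limsup_{t\to\infty}\|P_{>\xi}v(t)\|_{H^1(\rho,\infty)}\le C_\xi\rho^{-\nu}.
\]
Moreover $\|P_{\le\xi}v'\|_{L^2}\lesssim\xi$. By \eqref{eqLocal} and \eqref{eqKato}, $\int_t^{t+1}\|v'\|_{L^2(0,\rho)}^2\to0$. Letting $\rho\to\infty$ and then $\xi\to0$, we obtain
\begin{equation}\label{eqAverage}
 \int_t^{t+1}\|v'\|_{L^2}^2\to0 .
\end{equation}

Let $E(w)=\frac12\int_0^\infty|w'|^2-\frac1{2p}\int_0^\infty V[w]|w|^pr^{-\nu}$ be the conserved energy. Both $\eta(t)$ and $e^{-it\partial_r^2}v(t)$ tend weakly to $0$, and the potential energy is weakly continuous on radial functions. Therefore
\[
 E(w)=E(Q_{\kappa(t)})+\tfrac12\|w_+'\|_{L^2(0,\infty)}^2+\tfrac12\|v'(t)\|_{L^2(0,\infty)}^2+o(1).
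\]
Averaging over $(t,t+1)$ and using \eqref{eqLocal} and \eqref{eqAverage}, we see that $E(Q_{\kappa(t)})$ converges. The same identity then shows that $\|v'(t)\|_{L^2}\to0$. Since $\partial_\kappa E(Q_\kappa)=-\frac{\kappa^2}2\partial_\kappa\|Q_\kappa\|_{L^2}^2<0$, the function $\kappa(t)$ has a limit $\kappa_+$. This proves the decomposition, with $\psi_+=w_+/r$.

The convergence in $L^s$ follows from the Gagliardo--Nirenberg inequality and from the decay of $e^{it\Delta}\psi_+$ in $L^s$.
\end{proof}

\begin{proof}[Proof of corollary~\ref{corCompact}]
By compactness, $e^{-it\Delta}\psi(t)\rightharpoonup0$, so $\psi_+=0$. By compactness again, $e^{-i\vartheta(t)}\psi(t)\to u_{\kappa_+}$ in $H^1$. The orbital stability of $u_{\kappa_+}$, applied backwards from large times, shows that $\psi(0)$ equals $u_{\kappa_+}$ up to a phase.
\end{proof}

\end{document}
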